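\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\title{Holmgren's Uniqueness Theorem for Nonlinear Analytic Elliptic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Holmgren's uniqueness theorem for nonlinear real-analytic elliptic systems of any order $m$. Two solutions of class $\mathcal{C}^m$ up to a $\mathcal{C}^1$ piece of the boundary are equal if they have the same Cauchy data there and, in the fully nonlinear case, the same $m$-jet at one point. The data need not be analytic, the complex characteristics may have arbitrary and variable multiplicity, and we also obtain H\"older stability. The main tool is a Carleman estimate, proved with a weighted F.B.I. transform, that is stable under small analytic perturbations of the principal part.
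\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq 2$, be a connected open set, and let $\Gamma$ be a $\mathcal{C}^1$ piece of its boundary, \textit{i.e.} a nonempty relatively open subset of $\partial\Omega$ near each point of which $\Omega$ is, after a rotation, the region above the graph of a $\mathcal{C}^1$ function. For $u:\Omega\to\R^N$ and $m\geq1$ write $J^mu=(\partial^\alpha u)_{|\alpha|\leq m}$, and consider the system
\begin{equation}\label{eq:F}
F(x,J^mu(x))=0,
\end{equation}
where $F=F(x,U)$ is a real-analytic map from an open set of jets into $\R^M$. The system is elliptic at $(x,U)$ if the matrix
\[
\sum_{|\alpha|=m}\frac{\partial F}{\partial U_\alpha}(x,U)\,\xi^\alpha
\]
is injective for every $\xi\in\R^n\setminus 0$. We are interested in whether a solution is determined by its Cauchy data on $\Gamma$.

In 1901, E. Holmgren proved in \cite{holmgren} that the non-characteristic Cauchy problem for a \emph{linear} analytic system has at most one solution. The proof is by duality, and its extension to nonlinear systems is an old problem. In 1985, M. S. Baouendi, C. Goulaouic and F. Treves \cite{bgt} and G. M\'etivier \cite{metivier1985} obtained such an extension for first order scalar equations. In 1993, G. M\'etivier showed in \cite{metivier1993} that it fails in general (see also \cite{hormander1993}); his examples are not elliptic. In a survey of 2026, C. Laurent and C. Loyola remark that they know of no nonlinear Holmgren theorem, even for a special class of equations, other than the first order scalar one \cite[Section 2.1]{laurent}.

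For elliptic systems, solutions are real-analytic in $\Omega$, by a theorem that C. B. Morrey proved in 1958 \cite{morrey}. Uniqueness is therefore immediate if the solutions extend across $\Gamma$. For $M=N$, the Cauchy--Kovalevskaya theorem provides such an extension when $\Gamma$ and the data are analytic. For other data there is in general no extension. The difference of two solutions then satisfies a linear system whose coefficients are not analytic up to $\Gamma$, and the known way to proceed is to forget analyticity and to use Carleman estimates. This requires more regularity of the solutions and, above all, conditions on the characteristics. It works for real second order scalar equations, and under the hypotheses introduced in 1958 by A. P. Calder\'on \cite{calderon}, which ask for smooth complex roots of multiplicity at most two (see \cite{lerner}). Such hypotheses usually fail already for anisotropic elasticity (see \cite{honda} for a discussion and for a weaker sufficient condition). They cannot simply be removed, since in 1961 A. Pli\'s constructed in \cite{plis} a linear elliptic equation with $\mathcal{C}^\infty$ coefficients for which uniqueness fails. As far as we know, the problem for general analytic elliptic systems has remained open.

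Our main result solves it.

\begin{thm}\label{thm:main}
Let $u,v\in\mathcal{C}^m(\Omega\cup\Gamma;\R^N)$ be solutions of \eqref{eq:F}, and suppose that the system is elliptic at $(x,J^mu(x))$ and at $(x,J^mv(x))$ for every $x\in\Omega\cup\Gamma$. If $J^{m-1}u=J^{m-1}v$ on $\Gamma$, and $J^mu(x_0)=J^mv(x_0)$ for some $x_0\in\Gamma$, then $u=v$ in $\Omega$.
\end{thm}

The condition at $x_0$ selects a branch of the equation. It is automatic for quasilinear systems, and it is needed in general, as the solutions $\pm x_n^2$ of $(\Delta u)^2=4$ show. By the example of Pli\'s, the theorem is false if $F$ is only $\mathcal{C}^\infty$.

We shall deduce Theorem \ref{thm:main} from a stability estimate for continuous weak solutions of first order systems of the form
\begin{equation}\label{eq:balance}
\sum_{j=1}^n\partial_j\big[F_j(x,U)\big]+F_0(x,U)=0,
\end{equation}
where $F_0,\dots,F_n$ are real-analytic near $(x_0,U_0)\in\R^n\times\R^N$, with values in $\R^M$. We say that \eqref{eq:balance} is elliptic at $(x_0,U_0)$ if $\sum_{j=1}^n\xi_j\partial_UF_j(x_0,U_0)$ is injective for every $\xi\in\R^n\setminus0$.

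\begin{thm}\label{thm:stability}
Let $x_0\in\Gamma$, and let \eqref{eq:balance} be elliptic at $(x_0,U_0)$. There exist $\epsilon_0,c,\mu\in(0,1)$ such that, for every sufficiently small $r>0$, there is $C>0$ with the following property. If $U,V$ are continuous on $\overline\Omega\cap B(x_0,r)$, solve \eqref{eq:balance} weakly in $\Omega\cap B(x_0,r)$, and satisfy $|U-U_0|\leq\epsilon_0$ and $|V-U_0|\leq\epsilon_0$, then
\[
\|U-V\|_{L^2(\Omega\cap B(x_0,cr))}\leq C\,\|U-V\|_{L^2(\Gamma\cap B(x_0,r))}^{\mu}.
\]
\end{thm}

This also covers $\mathcal{C}^1$ weak solutions of second order systems in divergence form. At the end of the paper we apply it to nonlinear elasticity and to non-Newtonian fluids.

Behind both results is a linear theorem, in which the radius of analyticity of the coefficients is allowed to shrink in proportion to the distance to the boundary. Write $x=(x',x_n)$. Given a function $h$ on $\{|x'|<1\}$, we set
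\[
d(x)=x_n-h(x'),\qquad D_r=\{x\;:\;|x'|<r,\ |d(x)|<r\}.
\]

\begin{thm}\label{thm:linear}
Let $A_1,\dots,A_n$ be complex $M\times N$ matrices such that $\sum_j\xi_jA_j$ is injective for every $\xi\in\R^n\setminus0$, and let $0<\rho\leq1$. There exist $\epsilon,r_0,\mu\in(0,1)$ and $C>0$ with the following property. Suppose that $h$ has Lipschitz constant at most $\epsilon$, and that $Q_0,\dots,Q_n$ are smooth matrix functions on $D_1\cap\{d>0\}$ satisfying
\begin{equation}\label{eq:whitney}
|\partial^\alpha Q_j(x)|\leq\epsilon\,\alpha!\,(\rho\, d(x))^{-|\alpha|},\qquad\forall\alpha\in\mathbb{Z}_+^n.
\end{equation}
Set
\begin{equation}\label{eq:P}
Pv=\sum_{j=1}^n\partial_j\big((A_j+Q_j)v\big)+Q_0v.
\end{equation}
Then every $v\in L^2(D_1;\C^N)$ that vanishes where $d<0$ satisfies
\[
\|v\|_{L^2(D_{r_0})}\leq C\,\|Pv\|_{H^{-1}(D_1)}^\mu\,\|v\|_{L^2(D_1)}^{1-\mu}.
\]
\end{thm}

On a slab parallel to the boundary, whose thickness is comparable to its height, $P$ becomes after a dilation a small analytic perturbation of an operator with constant coefficients. For such operators we prove in section \ref{sec:FBI} a Carleman estimate with a linear weight, which loses only a factor $e^{2\delta\tau}$, with $\delta$ as small as we wish. In section \ref{sec:uniqueness} we add up these estimates, over all scales, against the weight $\sqrt{d}+|x'|^2$. The concavity of the square root gives at each scale a gain that exceeds the loss.

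The Carleman estimate combines two classical ideas. One is division by a polynomial by means of subharmonicity, due to B. Malgrange and L. Ehrenpreis (see \cite{hormanderbook}, where sums of derivatives of the polynomial play a central role, and \cite{treves} for estimates with Gaussian weights). The other is the use of exponential weights on the F.B.I. side, due to J. Sj\"ostrand \cite{sjostrand} (see also \cite{martinez}, and \cite{tataru,robbiano} for Gaussian frequency weights in uniqueness problems). What makes it possible to combine them, whatever the multiplicities, is a frequency weight that has a small Lipschitz constant and a convex corner at every characteristic point.

\section{Preliminaries}\label{sec:preliminaries}

We fix notation and prove two elliptic lemmas. We write $B_r=B(0,r)$ and $\|\cdot\|_E=\|\cdot\|_{L^2(E)}$, omitting $E$ when it is the whole space. The norm in $H^{-1}(E)$ of a distribution is the infimum of $\|f\|_E$ over its representations as $\sum_{j=1}^n\partial_jf_j+f_0$, where $f=(f_0,\dots,f_n)$. The Fourier--Laplace transform is $\hat w(\zeta)=\int e^{-ix\cdot\zeta}w(x)\,\dd x$. For a matrix function $q$ that is smooth in the $\rho$-neighborhood of a set $K$, we put
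\[
[q]_{K,\rho}=\sup\Big\{\frac{\rho^{|\alpha|}}{\alpha!}|\partial^\alpha q(x)|\;:\;\alpha\in\mathbb{Z}_+^n,\ \mathrm{dist}(x,K)<\rho\Big\}.
\]
Throughout the paper $A_1,\dots,A_n$ are as in Theorem \ref{thm:linear}, and
\[
P_0=\sum_{j=1}^nA_j\partial_j,\qquad A(\zeta)=\sum_{j=1}^n\zeta_jA_j.
\]
For real $\xi\neq0$, the left inverse $A(\xi)^+=(A(\xi)^*A(\xi))^{-1}A(\xi)^*$ is smooth and homogeneous of degree $-1$. Mikhlin's multiplier theorem has then two consequences. First, for compactly supported $W,g_1,\dots,g_n\in L^{2n}$,
\begin{equation}\label{eq:CZ}
P_0W=\sum_{j=1}^n\partial_jg_j\quad\Longrightarrow\quad\|W\|_{L^{2n}}\leq C\sum_{j=1}^n\|g_j\|_{L^{2n}}.
\end{equation}
Second, convolution with the inverse Fourier transform of $-iA(\xi)^+$ defines a bounded operator $E:L^{2n}(B_1)\to W^{1,2n}(B_1)$, and $EP_0W=W$ if $W\in W^{1,2n}(B_1)$ has compact support.

\subsection{Interior analyticity}

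We need Morrey's theorem in a scale invariant form. For determined second order systems such a statement is contained in \cite[Theorem 1]{koch}. We include a proof for \eqref{eq:balance}, by the well-known device of introducing complex parameters (see \cite{angenent,koch}).

\begin{lem}\label{lem:analytic}
Let \eqref{eq:balance} be elliptic at $(0,0)$. There exist $\epsilon_*,\sigma,C>0$ with the following property. If $\epsilon\leq\epsilon_*$, $B(y,2r)\subset B_\epsilon$, and $U$ is a continuous weak solution in $B(y,2r)$ with $|U|\leq\epsilon$, then the germ of $U$ at $y$ extends to a holomorphic function on $\{z\in\C^n:|z-y|<\sigma r\}$, bounded by $C\epsilon$.
\end{lem}

\begin{proof}
Take $A_j=\partial_UF_j(0,0)$, and subtract constants so that $F_j(0,0)=0$ for $j\geq1$. On $B_2$ set
\[
u(x)=U(y+rx),\qquad H_j(x)=F_j(y+rx,u(x))\quad(j\geq1),\qquad H_0(x)=rF_0(y+rx,u(x)).
\]
Then $\sum_{j\geq1}\partial_jH_j+H_0=0$. The functions $H_j$ and $G_j=H_j-A_ju$ are bounded by $C\epsilon$, and
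\[
|G_j(x)-G_j(\tilde x)|\leq C\epsilon\big(|u(x)-u(\tilde x)|+|x-\tilde x|\big).
\]
Fix $\chi\in\mathcal{C}^\infty_c(B_2)$ equal to $1$ on $B_1$. We have $P_0(\chi u)=g-\sum_j\partial_j(\chi G_j)$, where $g=\sum_j(\partial_j\chi)H_j-\chi H_0$ is bounded by $C\epsilon$. Let $\Delta$ be a difference quotient, with small step, in the variable $x_k$. Then $\Delta g$ is the $x_k$-derivative of an average of translates of $g$, and $|\Delta(\chi G_j)|\leq C\epsilon|\Delta(\chi u)|+C\epsilon$. So \eqref{eq:CZ} gives
\[
\|\Delta(\chi u)\|_{L^{2n}}\leq C\epsilon\|\Delta(\chi u)\|_{L^{2n}}+C\epsilon.
\]
For small $\epsilon$ it follows that $\|u\|_{\mathcal{W}}\leq C\epsilon$, where $\mathcal{W}=W^{1,2n}(B_1;\C^N)$. Recall that $\mathcal{W}$ embeds in the bounded continuous functions.

Fix now $\chi_1\in\mathcal{C}^\infty_c(B_1)$ with $\chi_1(0)=1$, and set $\Lambda_z(x)=x+\chi_1(x)z$ and $G=F_0+\sum_j\partial_{x_j}F_j$. For small $z\in\C^n$ and $W\in\mathcal{W}$, define
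\[
\mathcal{R}(z,W)=P_0W-\sum_{j,k=1}^n\big((\Lambda_z')^{-1}\big)_{kj}\,\partial_UF_j(y+r\Lambda_z,W)\,\partial_kW-rG(y+r\Lambda_z,W).
\]
If $\sigma$ is small and $\epsilon\leq\sigma$, this is a holomorphic map into $L^{2n}(B_1)$ for $|z|<\sigma$ and $\|W\|_{\mathcal{W}}\leq\sigma$. The total coefficient of $\partial_kW$ is $O(\sigma)$, so
\[
\|\mathcal{R}(z,W)-\mathcal{R}(z,\widetilde W)\|_{L^{2n}}\leq C\sigma\|W-\widetilde W\|_{\mathcal{W}},\qquad\|\mathcal{R}(z,0)\|_{L^{2n}}\leq C\epsilon,
\]
with $C$ independent of $\sigma$. Choosing first $\sigma$ and then $\epsilon_*$ small, we obtain that
\[
W\mapsto u-EP_0u+E\mathcal{R}(z,W)
\]
is a contraction, with constant $1/2$, of the closed ball of radius $\sigma$ in $\mathcal{W}$. Its fixed point $W_z$ is holomorphic in $z$, being the uniform limit of the iterates, and $\|W_z\|_{\mathcal{W}}\leq C\epsilon$.

For real $z$, the map $\Lambda_z$ is a diffeomorphism of $B_1$, and $u_z=u\circ\Lambda_z$ has norm at most $C\epsilon\leq\sigma$. By the chain rule, $P_0u_z=\mathcal{R}(z,u_z)$. Since $u_z-u$ has compact support, $u_z$ is the fixed point. Hence $W_z(0)=u(z)$ for real $z$, and $z\mapsto W_z(0)$ is the required extension of $u$.
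\end{proof}

\subsection{An estimate near the boundary}

\begin{lem}\label{lem:compact}
For every $\kappa>0$ there is $C_\kappa>0$ such that every $v\in L^2(B_2)$ that vanishes for $x_n<-1$ satisfies
\[
\|v\|_{B_1}\leq\kappa\|v\|_{B_2}+C_\kappa\|P_0v\|_{H^{-1}(B_2)}.
\]
\end{lem}

\begin{proof}
Otherwise there are such functions $v_k$ with $\|v_k\|_{B_1}=1$, $\|v_k\|_{B_2}\leq1/\kappa$ and $P_0v_k\to0$ in $H^{-1}(B_2)$. Any weak limit $v$ solves $P_0v=0$, so it is real-analytic, and it vanishes on an open set. Thus $v_k\to0$ weakly. If $\chi\in\mathcal{C}_c^\infty(B_2)$ equals $1$ on $B_1$, Rellich's theorem shows that $\chi v_k$ and $P_0(\chi v_k)$ tend to $0$ in $H^{-1}(\R^n)$. By ellipticity $\chi v_k\to0$ in $L^2$, a contradiction.
\end{proof}

\section{A Carleman estimate via a weighted F.B.I. transform}\label{sec:FBI}

This section is devoted to the following estimate, in which $P_0+\tau A_n$ is the conjugate of $P_0$ by $e^{-\tau x_n}$.

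\begin{thm}\label{thm:carleman}
Let $0<\rho\leq1$ and $0<\delta\leq\rho^2/(60n)$. There exist $\epsilon_1,\tau_1,C>0$, depending only on $\delta$ and $A_1,\dots,A_n$, with the following property. Let $\tau\geq\tau_1$, let $w,g_0,\dots,g_n\in L^2$ be supported in a compact set $K\subset\{|x_n|\leq1\}$, and let $[Q_j]_{K,\rho}\leq\epsilon_1$ for $j=0,\dots,n$. If
\begin{equation}\label{eq:conjugated}
\sum_{j=1}^n\partial_j\big((A_j+Q_j)w\big)+\tau(A_n+Q_0)w=\sum_{j=1}^n\partial_jg_j+\tau g_0,
\end{equation}
then
\[
\|w\|\leq Ce^{2\delta\tau}\sum_{j=0}^n\|g_j\|.
\]
\end{thm}

It will be important that $\epsilon_1$ depends neither on $\tau$ nor on $K$. For the rest of the section $\rho$ and $\delta$ are as in the theorem, and $\tau\geq1/\delta$.

\subsection{Multiplication by analytic functions}

For $w\in L^2$ with compact support, consider the F.B.I. transform
\[
Tw(x,\xi)=\int e^{-i\tau\xi\cdot y-\tau|x-y|^2/2}\,w(y)\,\dd y,\qquad(x,\xi)\in\R^{2n}.
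\]
Plancherel's theorem in $x$ gives
\begin{equation}\label{eq:plancherel}
\int|Tw(x,\xi)|^2\,\dd x=\int e^{-\tau|\xi-\eta|^2}|\hat w(\tau\eta)|^2\,\dd\eta.
\end{equation}
In particular $\|Tw\|^2=(2\pi/\tau)^n(\pi/\tau)^{n/2}\|w\|^2$. Given a function $\vartheta=\vartheta(\xi)$, we write $\|f\|_\vartheta=\|e^{\tau\vartheta}f\|_{L^2(\R^{2n})}$.

\begin{lem}\label{lem:multiplier}
Let $\vartheta:\R^n\to[0,\delta]$ have Lipschitz constant at most $\delta$, and let $w\in L^2$ be supported in a compact set $K$. Then
\[
\|T(qw)\|_\vartheta\leq2^{n+1}\,[q]_{K,\rho}\,\|Tw\|_\vartheta.
\]
\end{lem}

\begin{proof}
We may assume that $[q]_{K,\rho}=1$. Let $k$ be the least integer not smaller than $\delta\tau$, so that $k\leq2\delta\tau$. Define $T_\alpha w$ by inserting the factor $(y-x)^\alpha$ in the integral that defines $Tw$. We claim that
\begin{equation}\label{eq:moments}
\|T_\alpha w\|_\vartheta\leq(\rho/2)^{|\alpha|}\|Tw\|_\vartheta,\qquad|\alpha|\leq k.
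\end{equation}
Indeed, inserting instead the factor $e^{\tau a\cdot(y-x)}$, with $a=b+ic\in\C^n$, produces the function
\[
e^{\tau|b|^2/2-i\tau c\cdot x}\,Tw(x+b,\xi-c).
\]
It is holomorphic in $a$, its norm is at most $e^{\tau(|b|^2/2+\delta|c|)}\|Tw\|_\vartheta$, and its derivative of order $\alpha$ at $a=0$ is $\tau^{|\alpha|}T_\alpha w$. If $\ell=|\alpha|\geq1$, Cauchy's formula on the polydisc of radius $s$ gives
\[
\|T_\alpha w\|_\vartheta\leq\Big(\frac{\ell}{\tau s}\Big)^\ell e^{\tau(ns^2/2+\sqrt n\,\delta s)}\|Tw\|_\vartheta.
\]
Take $s=\ell/(\tau\rho_1)$, with $\rho_1=\rho/(2e)$. Since $s\leq2\delta/\rho_1$ and $8e^2<60$, the exponent is at most $2n\delta\ell/\rho_1^2\leq\ell$. This proves \eqref{eq:moments}.

Set $q_\alpha(x)=\partial^\alpha q(x)/\alpha!$ if $\mathrm{dist}(x,K)<\rho$, and $q_\alpha(x)=0$ otherwise. For $y\in K$ and $x\in\R^n$ write
\[
q(y)=\sum_{|\alpha|<k}q_\alpha(x)(y-x)^\alpha+r(x,y).
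\]
Then
\[
|r(x,y)|\leq\big(2\sqrt n\,|x-y|/\rho\big)^k.
\]
For $|x-y|<\rho$ this follows from Taylor's formula. For $|x-y|\geq\rho$ it follows by bounding $q(y)$, and each of the $k$ homogeneous parts of the sum, by $(\sqrt n|x-y|/\rho)^k$. Accordingly $T(qw)=\sum_{|\alpha|<k}q_\alpha T_\alpha w+R$. By \eqref{eq:moments}, the norm of the sum is at most $\sum_\alpha2^{-|\alpha|}\|Tw\|_\vartheta=2^n\|Tw\|_\vartheta$.

For the remainder we use Plancherel's theorem in $\xi$ and the inequality $t^{2k}e^{-\tau t^2/2}\leq(2k/(e\tau))^k$:
\[
\|R\|^2=\Big(\frac{2\pi}\tau\Big)^n\iint e^{-\tau|x-y|^2}|r(x,y)w(y)|^2\,\dd x\,\dd y\leq2^{n/2}\Big(\frac{8nk}{e\rho^2\tau}\Big)^k\|Tw\|^2.
\]
Now $8nk/(e\rho^2\tau)\leq16/(60e)<e^{-2}$ and $0\leq\tau\vartheta\leq k$. Therefore $\|R\|_\vartheta\leq2^{n/4}\|Tw\|_\vartheta$.
\end{proof}

\subsection{The weight}

We complexify only the last frequency variable. Let
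\[
X=\R^{n-1}\times\C=\{\zeta=\eta+i\gamma e_n\;:\;\eta\in\R^n,\ \gamma\in\R\},\qquad L(\zeta)=A(\zeta-ie_n).
\]
By ellipticity, there is $c>0$ such that $|L(\zeta)a|\geq c|\zeta||a|$ when $|\gamma|\leq3$ and $|\eta|$ is large. Hence
\[
\Sigma=\{\zeta\in X\;:\;|\gamma|\leq3,\ L(\zeta)\text{ is not injective}\}
\]
is compact. For a function $f$ on $X$, we denote by
\[
\mathcal{M}_sf(\zeta)=\frac1{2\pi}\int_0^{2\pi}f(\zeta+se^{i\omega}e_n)\,\dd\omega
\]
its mean over a circle in the variable $\zeta_n$.

\begin{lem}\label{lem:weight}
There is a function $\theta:X\to[0,\delta]$ with the following properties:
\begin{enumerate}
\item $\theta$ has Lipschitz constant at most $\delta$, and $\theta+|\eta|^2/2$ is convex in $\eta$;
\item if $\Psi=\theta-\gamma^2/(2\delta)$, there are open sets $O_1,\dots,O_I\subset X$ covering $\Sigma$, and positive numbers $s_1,\dots,s_I,c_0$, such that $\mathcal{M}_{s_i}\Psi\geq\Psi+c_0$ on $O_i$.
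\end{enumerate}
\end{lem}

\begin{proof}
The polynomial $p(\zeta)=\det(A_n^*L(\zeta))$ vanishes on $\Sigma$. It has degree $N$ in $\zeta_n$, with leading coefficient $\det(A_n^*A_n)\neq0$. Choose $\chi\in\mathcal{C}^\infty_c(X)$ equal to $1$ near $\Sigma$, and set
\[
\theta=\kappa\sum_{\ell=0}^{N-1}\big|\chi\,\partial_{\zeta_n}^\ell p\big|.
\]
For $f\in\mathcal{C}_c^\infty(X)$, the function $|f|=\sup_\omega\mathrm{Re}(e^{i\omega}f)$ is a supremum of functions that are uniformly bounded in $\mathcal{C}^2$. So $\theta\leq\delta$ and (1) hold if $\kappa>0$ is small.

Let $\zeta\in\Sigma$, and let $\nu\in\{1,\dots,N\}$ be the multiplicity of $\zeta_n$ as a root of $p(\zeta',\cdot)$. Near $\zeta$ every term of $\theta$ is subharmonic in $\zeta_n$, and $\partial_{\zeta_n}^{\nu-1}p$ has a simple zero at $\zeta_n$. Consequently
\[
\mathcal{M}_s\Psi(\zeta)-\Psi(\zeta)\geq\kappa\,|\partial_{\zeta_n}^\nu p(\zeta)|\,s-O(s^2),
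\]
which is positive for some small $s>0$. For this $s$, the function $\mathcal{M}_s\Psi-\Psi$ has a positive lower bound in a neighborhood of $\zeta$. Property (2) follows from the compactness of $\Sigma$.
\end{proof}

The F.B.I. transform averages frequencies against a Gaussian, and we have to compensate for this. Define, for $\xi\in\R^n$ and $\zeta=\eta+i\gamma e_n$,
\begin{align*}
\vartheta_\gamma(\xi)&=\inf_{\tilde\eta\in\R^n}\Big(\theta(\tilde\eta+i\gamma e_n)+\tfrac12|\xi-\tilde\eta|^2\Big),\\
\Theta(\zeta)&=\Big(\frac\tau\pi\Big)^{n/2}\int e^{2\tau\vartheta_\gamma(\xi)-\tau|\xi-\eta|^2}\,\dd\xi.
\end{align*}
Each $\vartheta_\gamma$ takes values in $[0,\delta]$ and has Lipschitz constant at most $\delta$. In particular,
\begin{equation}\label{eq:Theta1}
1\leq\Theta\leq e^{2\delta\tau}.
\end{equation}

\begin{lem}\label{lem:laplace}
There is $C=C(n)$ such that $C^{-1}\tau^{-n/2}e^{2\tau\theta}\leq\Theta\leq C\tau^{n/2}e^{2\tau\theta}$ on $X$.
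\end{lem}

\begin{proof}
Fix $\zeta$ and put $f(\xi)=2\vartheta_\gamma(\xi)-|\xi-\eta|^2$. We have $f\leq2\theta(\zeta)$ everywhere, and $f(\xi)\leq-|\xi-\eta|^2/2$ if $|\xi-\eta|\geq2$. This gives the upper bound.

Let $\xi_*$ be a subgradient at $\eta$ of the convex function $\theta(\cdot+i\gamma e_n)+|\cdot|^2/2$. The infimum defining $\vartheta_\gamma(\xi_*)$ is then attained at $\tilde\eta=\eta$. Hence $f(\xi_*)=2\theta(\zeta)$ and $|\xi_*-\eta|^2\leq2\delta\leq1$. On the ball $B(\xi_*,1/\tau)$ we thus have $\tau f\geq2\tau\theta(\zeta)-6$, and integration over this ball gives the lower bound.
\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Theorem \ref{thm:carleman}]
For $f\in L^2$ supported in $K$, and $Y\subset X$, set
\[
\mathcal{I}(f;Y)=\int_Y|\hat f(\tau\zeta)|^2\,\Theta(\zeta)\,e^{-\tau\gamma^2/\delta}\,\dd\eta\,\dd\gamma,\qquad\|f\|_*^2=\mathcal{I}(f;X).
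\]
Note that $\hat f(\tau\zeta)$ is the Fourier transform of $e^{\tau\gamma x_n}f$ at $\tau\eta$. Therefore, for each $\gamma$,
\begin{equation}\label{eq:slice}
\int|\hat f(\tau\zeta)|^2e^{-\tau\gamma^2/\delta}\,\dd\eta=\Big(\frac{2\pi}\tau\Big)^n\int|f(x)|^2e^{\delta\tau x_n^2}\,e^{-\tau(\gamma-\delta x_n)^2/\delta}\,\dd x.
\end{equation}
Integrating in $\gamma$ and using \eqref{eq:Theta1}, we get, with $c_\tau^2=(2\pi/\tau)^n(\pi\delta/\tau)^{1/2}$,
\begin{equation}\label{eq:equivalence}
c_\tau\|f\|\leq\|f\|_*\leq c_\tau e^{2\delta\tau}\|f\|.
\end{equation}
On the other hand, \eqref{eq:plancherel} shows that
\[
\|f\|_*^2=\Big(\frac\tau\pi\Big)^{n/2}\int\|T(e^{\tau\gamma x_n}f)\|_{\vartheta_\gamma}^2\,e^{-\tau\gamma^2/\delta}\,\dd\gamma.
\]
Applying Lemma \ref{lem:multiplier} for each $\gamma$, we obtain
\begin{equation}\label{eq:Qw}
\|Q_jw\|_*\leq2^{n+1}\epsilon_1\|w\|_*,\qquad j=0,\dots,n.
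\end{equation}
We now cover $X$ by the three sets
\[
Y_1=\{|\gamma|>3\},\qquad Y_2=O_1\cup\dots\cup O_I,\qquad Y_3=X\setminus(Y_1\cup Y_2).
\]

If $|\gamma|>3$ and $|x_n|\leq1$, then $(\gamma-\delta x_n)^2\geq2+(\gamma-\delta x_n)^2/2$. So \eqref{eq:slice} and \eqref{eq:Theta1} give
\[
\mathcal{I}(w;Y_1)\leq\sqrt2\,e^{2\delta\tau-2\tau/\delta}\|w\|_*^2.
\]

Since $w$ has compact support, $\log|\hat w(\tau\zeta)|$ is subharmonic in $\zeta_n$. By Lemma \ref{lem:weight} and Jensen's inequality, the function $H(\zeta)=|\hat w(\tau\zeta)|^2e^{2\tau\Psi(\zeta)}$ satisfies
\[
H\leq e^{-2c_0\tau}\exp(\mathcal{M}_{s_i}\log H)\leq e^{-2c_0\tau}\mathcal{M}_{s_i}H\quad\text{on }O_i.
\]
Lebesgue measure on $X$ is translation invariant, so $\int_{O_i}H\leq e^{-2c_0\tau}\int_XH$. Using Lemma \ref{lem:laplace} on both sides, we conclude that
\[
\mathcal{I}(w;Y_2)\leq C\tau^ne^{-2c_0\tau}\|w\|_*^2.
\]

The set $Y_3$ is closed and does not meet $\Sigma$. By compactness and ellipticity, there is $c>0$ such that $|L(\zeta)a|\geq c(1+|\zeta|)|a|$ on $Y_3$. The Fourier--Laplace transform of \eqref{eq:conjugated} at $\tau\zeta$, divided by $\tau$, reads
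\[
iL(\zeta)\hat w=\sum_{j=1}^ni\zeta_j\big(\hat g_j-\widehat{Q_jw}\big)+\hat g_0-\widehat{Q_0w}.
\]
Together with \eqref{eq:Qw}, this yields
\[
\mathcal{I}(w;Y_3)\leq C\sum_{j=0}^n\|g_j\|_*^2+C\epsilon_1^2\|w\|_*^2.
\]

All the constants depend only on $\delta$ and $A_1,\dots,A_n$. We add the three estimates, with $\epsilon_1$ small and $\tau$ large, and absorb the terms containing $\|w\|_*$. The result is $\|w\|_*\leq C\sum_j\|g_j\|_*$, and the theorem follows from \eqref{eq:equivalence}.
\end{proof}

\section{Uniqueness in the Cauchy problem}\label{sec:uniqueness}

We shall now prove the theorems stated in the introduction. The first step is an estimate at a single scale. Let
\[
\phi(t)=4\big(\sqrt{1+t/2}-1\big).
\]
Since $\phi(0)=0$, $\phi'(0)=1$ and $\phi''\leq-1/8$ on $[-1,1]$, we have
\begin{equation}\label{eq:concave}
\phi(t)\leq t-t^2/16,\qquad|t|\leq1.
\end{equation}

\begin{prop}\label{prop:slab}
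Let $0<\rho\leq1$. There exist $R,\lambda_0\geq1$ and $\epsilon_2,\beta\in(0,1/2)$ with the following property. Let $S=\{z:|z'|<R,\ |z_n|<1\}$, and let $P$ be given by \eqref{eq:P}, with $[Q_j]_{S,\rho}\leq\epsilon_2$ for $j=0,\dots,n$. If $v,f\in L^2(S)$ and $Pv=\sum_{j=1}^n\partial_jf_j+f_0$ in $S$, then
\[
\|e^{-\lambda\phi(z_n)}v\|_{B_\beta}\leq e^{-\lambda/100}\|e^{-\lambda\phi(z_n)}v\|_S+e^{2\lambda}\|f\|_S,\qquad\forall\lambda\geq\lambda_0.
\]
\end{prop}

\begin{proof}
Take $\delta=\min\{\rho^2/(60n),10^{-3}\}$, and let $\epsilon_1$ be given by Theorem \ref{thm:carleman}. Let $\chi\in\mathcal{C}_c^\infty(S)$ be equal to $1$ on $\frac12S$, and set
\[
\Phi(z)=z_n+|z'|^2/R^2,\qquad b=\chi e^{-\lambda\Phi},\qquad w=bv.
\]
A direct computation shows that $w$ solves \eqref{eq:conjugated}, with $\tau=\lambda$, with $Q_0$ replaced by
\[
\widetilde Q_0=Q_n+\lambda^{-1}Q_0+2R^{-2}\sum_{j<n}z_j(A_j+Q_j),
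\]
and with $g_j=bf_j$ for $j\geq1$, and
\[
\lambda g_0=bf_0-\sum_{j=1}^n(\partial_jb)f_j+e^{-\lambda\Phi}\sum_{j=1}^n(\partial_j\chi)(A_j+Q_j)v.
\]
By Leibniz's rule, $[z_jq]_{S,\rho}\leq(R+2)[q]_{S,\rho}$. Hence $[\widetilde Q_0]_{S,\rho}\leq2\epsilon_2+C/R$ for $\lambda\geq1$. We fix $\epsilon_2$ small and $R$ large so that this is at most $\epsilon_1$. Theorem \ref{thm:carleman} then applies, with $K=\mathrm{supp}\,\chi$.

On $S$ we have $\Phi\geq-1$. By \eqref{eq:concave}, $\Phi-\phi(z_n)\geq1/64$ on the support of $\nabla\chi$. Finally, $\Phi-\phi(z_n)\leq\delta$ on $B_\beta$ if $\beta$ is small. Therefore
\[
\|e^{-\lambda\phi(z_n)}v\|_{B_\beta}\leq e^{\delta\lambda}\|w\|\leq Ce^{3\delta\lambda}\Big(e^{-\lambda/64}\|e^{-\lambda\phi(z_n)}v\|_S+e^\lambda\|f\|_S\Big).
\]
Since $1/64-3\delta>1/100$, the assertion holds for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
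Write $Pv=\sum_{j=1}^n\partial_jf_j+f_0$, with $f\in L^2(D_1)$. Let $R,\lambda_0,\epsilon_2,\beta$ be given by Proposition \ref{prop:slab}, with $\rho/4$ in place of $\rho$. Fix $r_1>0$ such that $4R\sqrt{r_1}\leq1/800$, and suppose that
\begin{equation}\label{eq:eps}
\epsilon\leq\epsilon_2,\qquad2\epsilon(R+1)\leq1/800.
\end{equation}
We shall choose $\lambda_1\geq\lambda_0$, then $\kappa>0$, and finally decrease $\epsilon$. None of these choices depends on the large parameter $\tau$. Set
\[
\psi(x)=\sqrt{\max\{d(x),0\}}+|x'|^2,\qquad D=\{|x'|<1/2,\ 0<d<r_1\},\qquad s=(4\lambda_1/\tau)^2.
\]
We estimate $e^{-\tau\psi}v$ separately on $D'=D\cap\{d\geq s\}$ and on $D''=D\cap\{d<s\}$.

\medskip
\textit{Step 1: the set $D'$.} Let $y\in D'$, and put $r=d(y)$ and $\lambda=\tau\sqrt r/4$, so that $\lambda_1\leq\lambda\leq\tau/4$. We use the coordinates $z$ given by $x=y+rz/2$, and write $S_y=y+\frac r2S$. If $\mathrm{dist}(z,S)<\rho/4$, then $|x'|<1$ and
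\[
d(x)=r(1+z_n/2+a),\qquad|a|\leq\epsilon(R+1)/2.
\]
In particular $r/4\leq d(x)\leq2r$. In the new coordinates the equation keeps its form, with $Q_0$ and $f_0$ multiplied by $r/2$. By \eqref{eq:whitney}, its coefficients satisfy $[Q_j]_{S,\rho/4}\leq\epsilon$. Moreover, for $z\in S$,
\[
\tau\psi(x)-\tau\psi(y)=\lambda\phi(z_n)+\lambda\mathcal{E}(z),\qquad|\mathcal{E}|\leq4|a|+4R\sqrt r\leq1/400.
\]
We apply Proposition \ref{prop:slab} and multiply by $e^{-\tau\psi(y)}\leq1$, obtaining
\begin{equation}\label{eq:local}
\|e^{-\tau\psi}v\|_{B(y,\beta r/2)}\leq e^{-\lambda_1/200}\|e^{-\tau\psi}v\|_{S_y}+e^\tau\|f\|_{S_y}.
\end{equation}

By Vitali's covering lemma, there are points $y_k\in D'$ such that the balls $B(y_k,\beta d(y_k)/10)$ are disjoint and the balls $B(y_k,\beta d(y_k)/2)$ cover $D'$. If $x\in S_{y_k}$, then $d(x)/2\leq d(y_k)\leq4d(x)$ and $|x-y_k|\leq Rd(y_k)$. Comparing volumes, we see that each point lies in at most $J_1=(100R/\beta)^n$ of the sets $S_{y_k}$. Fix $\lambda_1\geq\lambda_0$ such that $2J_1e^{-\lambda_1/100}\leq1/4$. Squaring \eqref{eq:local} and summing, we get
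\begin{equation}\label{eq:interior}
\|e^{-\tau\psi}v\|_{D'}^2\leq\tfrac14\|e^{-\tau\psi}v\|_{D_1}^2+Ce^{2\tau}\|f\|_{D_1}^2.
\end{equation}

\medskip
\textit{Step 2: the set $D''$.} Let $\{y_k'\}$ be a maximal $s$-separated subset of $\{|y'|<1/2\}$, and now let $y_k=(y_k',h(y_k'))$. The balls $B(y_k,3s)$ cover $D''$. For large $\tau$ the balls $B^k=B(y_k,6s)$ are contained in $D_1$, and each point lies in at most $J_2=J_2(n)$ of them. In the coordinates given by $x=y_k+3sz$, the function $v$ vanishes on $B_2\cap\{z_n<-1\}$, and
\[
P_0v=\sum_{j=1}^n\partial_j(f_j-Q_jv)+3s(f_0-Q_0v).
\]
Thus Lemma \ref{lem:compact} gives
\[
\|v\|_{B(y_k,3s)}\leq\big(\kappa+(n+1)C_\kappa\epsilon\big)\|v\|_{B^k}+C_\kappa\|f\|_{B^k}.
\]
The oscillation of $\tau\psi$ on $B^k$ is at most $3\tau\sqrt s+24\tau s$, which is less than $13\lambda_1$ for large $\tau$. Fix $\kappa$ such that $8J_2\kappa^2e^{26\lambda_1}\leq1/4$, and then fix $\epsilon$ satisfying \eqref{eq:eps} and $(n+1)C_\kappa\epsilon\leq\kappa$. Inserting the weight, squaring and summing, we get
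\begin{equation}\label{eq:layer}
\|e^{-\tau\psi}v\|_{D''}^2\leq\tfrac14\|e^{-\tau\psi}v\|_{D_1}^2+C\|f\|_{D_1}^2.
\end{equation}

\medskip
\textit{Step 3: conclusion.} Set $2b=\min\{1/4,\sqrt{r_1}\}$. At almost every point of $D_1\setminus D$, either $v=0$ or $\psi\geq2b$. Adding \eqref{eq:interior} and \eqref{eq:layer}, and absorbing the contribution of $D$ to the right-hand side, we obtain
\[
\|e^{-\tau\psi}v\|_D^2\leq e^{-4b\tau}\|v\|_{D_1}^2+Ce^{2\tau}\|f\|_{D_1}^2.
\]
Choose $r_0<r_1$ such that $\psi\leq b$ on $D_{r_0}$. Then there is $\tau_0$ such that
\[
\|v\|_{D_{r_0}}\leq e^{-b\tau}\|v\|_{D_1}+Ce^{2\tau}\|f\|_{D_1},\qquad\forall\tau\geq\tau_0.
\]
This implies $\|v\|_{D_{r_0}}\leq C\|f\|_{D_1}^\mu\|v\|_{D_1}^{1-\mu}$, with $\mu=b/(b+2)$. Indeed, the inequality is trivial if $\|v\|_{D_1}\leq e^{(b+2)\tau_0}\|f\|_{D_1}$. Otherwise we choose $\tau$ with $\|v\|_{D_1}=e^{(b+2)\tau}\|f\|_{D_1}$, or let $\tau\to\infty$ if $f=0$. It remains to take the infimum over $f$.
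\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
We may assume that $x_0=0$ and $U_0=0$, and that near the origin $\Omega=\{x_n>h(x')\}$, with $h(0)=0$ and $\nabla h(0)=0$. Let $r\leq\epsilon_0$, and put $A_j=\partial_UF_j(0,0)$ for $j\geq1$. Define
\[
\mathcal{A}_j(x)=\int_0^1\partial_UF_j\big(x,V(x)+t(U(x)-V(x))\big)\,\dd t,\qquad j=0,\dots,n.
\]
Let $v=U-V$ in $\Omega$, and $v=0$ elsewhere. Then $\sum_{j\geq1}\partial_j(\mathcal{A}_jv)+\mathcal{A}_0v=0$ in $\Omega\cap B_r$.

We now dilate $B_r$ to $B_4$, keeping the same notation. The equation becomes $Pv=0$ in $\{d>0\}$, where $P$ is given by \eqref{eq:P}, with $Q_j=\mathcal{A}_j-A_j$ for $j\geq1$ and $Q_0=\frac r4\mathcal{A}_0$. The Lipschitz constant of $h$ on $\{|x'|<4\}$ tends to $0$ with $r$. So, for small $r$, the ball $B(y,d(y)/2)$ is contained in $\Omega\cap B_4$ for every $y\in D_1\cap\{d>0\}$.

By Lemma \ref{lem:analytic}, applied in the original coordinates, $U$ and $V$ extend holomorphically to the complex ball with center $y$ and radius $\sigma d(y)/4$, and are bounded there by $C\epsilon_0$. The same is then true of $Q_0,\dots,Q_n$. By Cauchy's inequalities, \eqref{eq:whitney} holds with $C\epsilon_0$ in place of $\epsilon$, and with a number $\rho$ that depends only on $\sigma$ and $n$. Hence Theorem \ref{thm:linear} applies if $\epsilon_0$ and $r$ are small.

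The functions $\mathcal{A}_jv$ are smooth in $\{d>0\}$ and continuous up to $\{d=0\}$. We apply the divergence theorem on $\{d>t\}$ and let $t\to0^+$. This shows that, in the sense of distributions in $D_1$,
\[
Pv=\partial_n\big(g(x')\mathbf{1}_{\{d>0\}}\big),\qquad g(x')=\Big(\mathcal{A}_n-\sum_{j<n}(\partial_jh)\mathcal{A}_j\Big)(U-V)\Big|_{x_n=h(x')}.
\]
Therefore $\|Pv\|_{H^{-1}(D_1)}\leq C\|U-V\|_{L^2(\Gamma\cap B_4)}$. Since $v$ is bounded and $B_{r_0/2}\subset D_{r_0}$, the theorem follows, with $c=r_0/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with an algebraic remark. Let $\xi\in\R^n\setminus0$, and let the vectors $a_\beta$, $|\beta|=m$, satisfy
\begin{equation}\label{eq:rankone}
\xi_ja_{\alpha+e_k}=\xi_ka_{\alpha+e_j},\qquad|\alpha|=m-1,\quad1\leq j,k\leq n.
\end{equation}
Then $a_\beta=\xi^\beta b$ for some vector $b$. To see this, choose $k$ with $\xi_k\neq0$, and apply \eqref{eq:rankone} repeatedly to get $a_\beta=\xi^\beta\xi_k^{-m}a_{me_k}$.

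The jets $U=J^mu$ and $V=J^mv$ are continuous weak solutions of the system
\[
\begin{cases}
\partial_jU_\alpha-U_{\alpha+e_j}=0,&|\alpha|\leq m-1,\\
\partial_jU_{\alpha+e_k}-\partial_kU_{\alpha+e_j}=0,&|\alpha|=m-1,\\
\partial_j\big[F(x,U)\big]=0,
\end{cases}
\qquad1\leq j,k\leq n,
\]
which is of the form \eqref{eq:balance}. Suppose that $(a_\alpha)_{|\alpha|\leq m}$ is in the kernel of its symbol at $\xi\neq0$. The first line gives $a_\alpha=0$ for $|\alpha|<m$, and the second gives $a_\beta=\xi^\beta b$ for $|\beta|=m$. The third gives $b=0$ wherever \eqref{eq:F} is elliptic. So this system is elliptic along $U$ and along $V$. By Lemma \ref{lem:analytic}, $u$ and $v$ are real-analytic in $\Omega$.

Let $\nu$ be the unit normal to $\Gamma$. For $|\alpha|=m-1$, the function $\partial^\alpha(u-v)$ vanishes on $\Gamma$, so its gradient is normal there. Thus the vectors $\partial^\beta(u-v)$ satisfy \eqref{eq:rankone} with $\xi=\nu$, and $\partial^\beta(u-v)=\nu^\beta b$ on $\Gamma$ for $|\beta|=m$. On $\Gamma$, near $x_0$, we then have
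\[
0=F(x,U)-F(x,V)=\Big(\sum_{|\beta|=m}\nu^\beta\int_0^1\frac{\partial F}{\partial U_\beta}\big(x,V+t(U-V)\big)\,\dd t\Big)b.
\]
Since $U(x_0)=V(x_0)$, the matrix in parentheses is injective at $x_0$, and hence near $x_0$. Therefore $U=V$ on $\Gamma$ near $x_0$. (For a quasilinear system this matrix is the principal symbol, and the hypothesis at $x_0$ is not needed.)

Theorem \ref{thm:stability}, with $U_0=U(x_0)$ and $r$ small, gives $u=v$ in a nonempty open subset of $\Omega$. As $\Omega$ is connected, $u=v$ in $\Omega$.
\end{proof}

\subsection{Nonlinear elasticity}

Let $W(x,G)$ be a stored energy function, real-analytic for $x$ in a neighborhood of $\Omega\cup\Gamma$ and for $n\times n$ matrices $G$ with $\det G>0$. Assume that it is strongly elliptic, \textit{i.e.}
\[
\partial_G^2W(x,G)[a\otimes\xi,a\otimes\xi]>0,\qquad\forall a,\xi\in\R^n\setminus0.
\]
Given a real-analytic body force $f(x,u)$, the equilibrium equations are
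\begin{equation}\label{eq:elasticity}
\mathrm{div}\,\partial_GW(x,\nabla u)+f(x,u)=0.
\end{equation}
We make no assumption of isotropy, and none on the size of the strain.

\begin{cor}\label{cor:elasticity}
Let $u,v\in\mathcal{C}^1(\Omega\cup\Gamma;\R^n)$ be weak solutions of \eqref{eq:elasticity} whose Jacobian determinants are positive on $\Omega\cup\Gamma$. If $u=v$ and $\partial_GW(x,\nabla u)\nu=\partial_GW(x,\nabla v)\nu$ on $\Gamma$, then $u=v$ in $\Omega$.
\end{cor}

\begin{proof}
The pair $(u,G)=(u,\nabla u)$ solves the system formed by $\nabla u-G=0$, $\mathrm{curl}\,G=0$ and $\mathrm{div}\,\partial_GW(x,G)+f(x,u)=0$. It is of the form \eqref{eq:balance}. An element of the kernel of its symbol has the form $(0,a\otimes\xi)$, and strong ellipticity forces $a=0$.

On $\Gamma$ we have $\nabla u-\nabla v=a\otimes\nu$ for some vector $a$. The determinant is affine along the segment from $\nabla v$ to $\nabla u$, so it remains positive. Equality of the tractions gives
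\[
0=\int_0^1\partial_G^2W(x,\nabla v+t\,a\otimes\nu)[a\otimes\nu,a\otimes\nu]\,\dd t,
\]
whence $a=0$. We conclude by Theorem \ref{thm:stability} and Lemma \ref{lem:analytic}.
\end{proof}

\subsection{Further examples}

\begin{exa}
Theorem \ref{thm:main} applies to $\Delta^ku=G(x,J^{2k-1}u)$ for every $k\geq1$ and every real-analytic $G$. Here the complex characteristics have multiplicity at least $k$, so Calder\'on's hypotheses fail for $k\geq3$.
\end{exa}

\begin{exa}
Theorem \ref{thm:stability} also covers systems of mixed order. Let $\mathcal{S}$ be a real-analytic map from the symmetric matrices to themselves, with positive definite differential. The stationary flows of the corresponding incompressible fluid solve
\[
\mathrm{div}\big(\mathcal{S}(Du)-\pi\,\mathrm{Id}-u\otimes u\big)=0,\qquad\mathrm{div}\,u=0,
\]
where $Du$ is the symmetric part of $\nabla u$. Take $(u,G,\pi)$ as unknown, with $G=\nabla u$ as above, and write the last equation as $\nabla(\mathrm{tr}\,G)=0$. An element of the kernel of the symbol has the form $(0,a\otimes\xi,b)$, with $a\cdot\xi=0$. Pairing the momentum equation with $a$ gives $a=0$, and then $b=0$. The same computation, with $\xi=\nu$, shows that $u$ and the traction $(\mathcal{S}(Du)-\pi\,\mathrm{Id})\nu$ determine $\nabla u$ and $\pi$ on $\Gamma$. Therefore a weak solution with $u\in\mathcal{C}^1(\Omega\cup\Gamma)$ and $\pi\in\mathcal{C}^0(\Omega\cup\Gamma)$ is determined in $\Omega$ by its velocity and its traction on $\Gamma$.
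\end{exa}

\end{document}
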